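\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lm}{Lemma}[section]
\newtheorem{pr}[lm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[lm]{Definition}
\newcommand{\cftf}{$C(4)$--$T(4)$}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title[Locally elliptic actions]{Locally elliptic actions on systolic and small cancellation complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a finitely generated group acting on a systolic complex has bounded orbits or contains a loxodromic element. Nothing is assumed about dimension, local finiteness or stabilisers. This settles the systolic case of a conjecture of Haettel and Osajda. We also show that every locally elliptic action of a finitely generated group on a simply connected graphical $C(6)$ or \cftf\ complex has a global fixed point, which removes the freeness assumption from a theorem of Duda.
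\end{abstract}

\maketitle

\section{Introduction}

Small cancellation complexes are among the basic examples of combinatorial nonpositive curvature, and one expects them to share the fixed point properties of trees. Call an action \emph{locally elliptic} if each group element has a fixed point. Duda \cite[Theorem 2]{Dud} proved that a locally elliptic action on a simply connected $C(6)$, \cftf\ or $C(3)$--$T(6)$ complex has a global fixed point, provided that it is free on the $1$-skeleton. In the $C(6)$ case his argument takes place in the Wise complex, which is systolic and may have infinite dimension.

Haettel and Osajda \cite[Section 2.1]{HaO} conjectured that a finitely generated group acting on a nonpositively curved complex has bounded orbits as soon as each of its elements does. For CAT$(0)$ cube complexes and for Helly graphs this is false without a bound on the dimension. For systolic complexes they predicted that no such bound is needed \cite[Section 2.1, Remark (D)]{HaO}. Our main result confirms this in a stronger form. An automorphism $g$ of a connected graph is \emph{loxodromic} if $\lim d(x,g^nx)/n>0$.

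\begin{theorem}\label{thm:A}
Let a finitely generated group $G$ act by automorphisms on an arbitrary systolic complex. Then either $G$ has bounded orbits or $G$ contains a loxodromic element.
\end{theorem}

Finite generation is needed already for trees \cite[I.6.1]{Ser}. Bounded orbits cannot be replaced by a fixed point, since an infinite group acts without one on the simplex spanned by its elements. If the complex is locally finite, then bounded orbits do give a fixed point by \cite{CO}. The following is immediate.

\begin{cor}
Every automorphism of a systolic complex has bounded orbits or is loxodromic. Every action of a finitely generated torsion group on a systolic complex has bounded orbits.
\end{cor}

For small cancellation complexes we obtain fixed points without freeness or local finiteness. We work with graphical complexes, which include the classical ones; see Section~\ref{s:sc} for the conventions.

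\begin{theorem}\label{thm:B}
Let $G=\langle s_1,\dots,s_m\rangle$ act by automorphisms on a simply connected graphical $C(6)$ or \cftf\ complex $X$. Assume that no element is loxodromic on the $1$-skeleton.
\begin{enumerate}
\item If each $s_i$ and each $s_is_j$ fixes a point of $X$, then so does $G$.
\item If $X$ is $C(6)$, then $G$ preserves a tree in the barycentric subdivision of $X$.
\end{enumerate}
In particular, every locally elliptic action of a finitely generated group on $X$ has a global fixed point.
\end{theorem}

The last assertion is known for $C(3)$--$T(6)$ complexes \cite{Dud,Gui}, so it holds under all three conditions. Finite generation can be exchanged for a bound on stabilisers. The case of trivial stabilisers recovers the $C(6)$ and \cftf\ cases of Duda's theorem.

\begin{cor}\label{cor:C}
Let a group $G$ act locally elliptically on a simply connected graphical $C(6)$ or \cftf\ complex. If the stabilisers of vertices of the $1$-skeleton have bounded order, then $G$ is finite and fixes a point.
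\end{cor}

\subsection*{Related results}
Haettel and Osajda \cite{HaO} proved their conjecture for graphs of finite combinatorial dimension, which covers locally finite graphical \cftf\ complexes, and for strongly rigid actions on $18$-systolic complexes. Elsner \cite{Els} classified single automorphisms of uniformly locally finite systolic complexes. Duda and Gui \cite{DG} treated torsion groups acting freely on the $1$-skeleton of a graphical \cftf\ complex and, under an extra hypothesis, of a graphical $C(6)$ complex. They asked whether that hypothesis can be removed, and whether freeness is needed for finitely generated groups. They also showed that finite order automorphisms fix points, so Corollary~\ref{cor:C} answers the first question and Theorem~\ref{thm:B} answers the fixed point part of the second. For CAT$(0)$ spaces see \cite{NOP,IK,HIJKW,Sch}.

\subsection*{Idea of the proofs}
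As in the CAT$(0)$ setting \cite{IK}, the proof of Theorem~\ref{thm:A} is divided according to whether orbits grow linearly. If they do, we close up a typical trajectory by recurrence. The graph metric alone cannot certify the result, because the boundary of a large flat hexagon is a local geodesic. We therefore follow the trajectory in a second invariant metric, which detects such corners. If orbits grow sublinearly, we construct an invariant horofunction and study the cones of paths descending from vertices. If some cone widens at the maximal rate, its sections are quasi-trees and yield a loxodromic element. Otherwise the cones are ordered by eventual inclusion, and this order bounds the orbits.

For Theorem~\ref{thm:B} we collapse free edges of an invariant subcomplex. Either a graph remains, or geodesics in the Wise graph can be extended within the subcomplex forever, which gives a loxodromic element. The passage to cocompact subcomplexes without free edges is borrowed from \cite{NOP}, and the extension argument uses Cannon's idea of cone types.

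\subsection*{Structure of the paper}
Sections \ref{s:def} and \ref{s:sys} contain definitions and lemmas on systolic complexes. Section~\ref{s:lin} deals with linear growth. Sections \ref{s:height} and \ref{s:horo} deal with sublinear growth. Section~\ref{s:sc} concerns small cancellation, and the results above are deduced in Section~\ref{s:proofs}.

\section{Basic definitions}\label{s:def}

We identify a connected graph with its vertex set, equipped with the path metric $d$. The ball of radius $n$ around a set $Y$ is $B_n(Y)$. The \emph{defect} of a triple and the \emph{interval} between two vertices are
\[
e(x,u,y)=d(x,u)+d(u,y)-d(x,y),\qquad I(x,y)=\{u: e(x,u,y)=0\}.
\]
The \emph{layers} of $I(x,y)$ are the sets $B_j(x)\cap B_{d(x,y)-j}(y)$. A set is \emph{convex} if it contains the interval between any two of its vertices. A \emph{walk} of length $r$ is a sequence $(x_0,\dots,x_r)$ in which consecutive vertices are equal or adjacent.

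A graph is $\delta$-\emph{hyperbolic} if all quadruples of vertices satisfy
\begin{equation}\label{eq:hyp}
d(x,y)+d(u,w)\le\max\{d(x,u)+d(y,w),\,d(x,w)+d(y,u)\}+\delta .
\end{equation}
Equivalently, $e(x,u,y)\ge\min\{e(x,u,w),e(w,u,y)\}-\delta$. A graph is \emph{chordal} if it has no induced cycle of length at least $4$.

\begin{lm}\label{l:chordal}
In a connected chordal graph, each vertex of a geodesic is within distance $1$ of any path with the same endpoints. Hence such graphs are $\delta_0$-hyperbolic for a universal $\delta_0$.
\end{lm}

\begin{proof}
If a vertex $m$ fails this, then its two neighbours on the geodesic are joined by a path whose interior avoids $B_1(m)$. A shortest such path forms with $m$ an induced cycle of length at least $4$. It follows that geodesic triangles are uniformly slim.
\end{proof}

\section{Systolic complexes}\label{s:sys}

A flag simplicial complex is \emph{systolic} if it is connected, simply connected, and its vertex links have no induced cycles of length $4$ or $5$. In Sections \ref{s:sys}--\ref{s:horo}, $X$ denotes the $1$-skeleton of a systolic complex; we call it a \emph{systolic graph}. We use the following standard facts \cite{Che,FJ,JS,CCHO}, none of which requires local finiteness or finite dimension.

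\begin{enumerate}[(S1)]
\item A connected graph is systolic if and only if it has no isometric cycle of length greater than $3$. In particular, $X$ has no induced $4$- or $5$-cycles. Full subcomplexes of systolic complexes are aspherical.
\item Balls around convex sets, in particular around cliques, are convex.
\item Let $Y$ be convex and $n\ge1$. The neighbours of a vertex that are closer to $Y$ form a clique. The vertices of a finite clique, all at distance $n$ from $Y$, have a common neighbour at distance $n-1$ from $Y$.
\item Given $x,y,z$, choose $z'\in I(z,x)\cap I(z,y)$ farthest from $z$, then $x'\in I(x,z')\cap I(x,y)$ farthest from $x$, and then $y'\in I(y,z')\cap I(y,x')$ farthest from $y$. Then $x,x',y',y$ lie in this order on a geodesic, and similarly for the other two pairs. There is $k$ such that each of $x',y',z'$ is at distance exactly $k$ from every vertex of the interval between the other two. We call $x'y'z'$ a \emph{quasi-median} of size $k$.
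\end{enumerate}

Let $(x_0,\dots,x_r)$ be a walk at constant distance $n\ge1$ from a convex set $Y$. By (S3) there is a walk $(m_1,\dots,m_r)$ at distance $n-1$ from $Y$, with $m_i$ adjacent to $x_{i-1}$ and $x_i$. We call this \emph{pushing} the walk towards $Y$. The new walk may be \emph{extended} at its ends by any neighbours of $x_0$ and $x_r$ that are closer to $Y$.

Put
\[
V_z(x,y)=d(z,x)+d(z,y)-2d(z,I(x,y)),\qquad V(x,y)=\min_z V_z(x,y).
\]
In the triangulated plane, $V(x,y)$ is the length of the shorter side of the parallelogram $I(x,y)$. The subgraph used in the next proof also appears in \cite{HoO}.

\begin{lm}\label{l:V}\leavevmode
\begin{enumerate}
\item In the notation of (S4), the function $d(z,\cdot)$ decreases at unit rate from $x$ to $x'$, is constant on $I(x',y')$, and increases at unit rate from $y'$ to $y$. Moreover, $V_z(x,y)=d(x,x')+d(y',y)$.
\item $D=2d-V$ is an $\operatorname{Aut}(X)$-invariant metric with $d\le D\le 2d$. In particular, $V$ is $4$-Lipschitz in each variable.
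\item We have $d(u,I(x,y))\le e(x,u,y)$. The Hausdorff distance between $I(x,y)$ and $I(\bar x,\bar y)$ is at most $3d(x,\bar x)+3d(y,\bar y)$.
\end{enumerate}
\end{lm}

\begin{proof}
Let $f=d(z,\cdot)$, and let $D_z$ be the path metric of the subgraph formed by the edges on which $f$ is not constant. By (S3), any other edge can be replaced by two such edges, so $d\le D_z\le2d$. Making these replacements along a geodesic through a vertex of $I(x,y)$ nearest to $z$ gives $D_z\le 2d-V_z$.

On a shortest path for $D_z$, an interior local maximum of $f$ can be replaced by a vertex two steps closer to $z$, again by (S3). So some shortest path first approaches $z$ and then recedes from it. Thus
\[
D_z(x,y)=d(x,z')+d(z',y)=2d(x,y)-d(x,x')-d(y',y).
\]
Since $f(x')=f(y')\ge d(z,I(x,y))$, the right side is at least $2d(x,y)-V_z(x,y)$. Hence $D_z=2d-V_z$, and $f(x')$ is the minimum of $f$ on $I(x,y)$. Together with (S2) this gives (1). Also $D=\max_zD_z$, which gives (2).

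Finally, $2d(z,I(x,y))=D_z(x,y)-2d(x,y)+d(z,x)+d(z,y)$. This is at most $2e(x,z,y)$, and it changes by at most $5$ when $x$ or $y$ moves to a neighbour. This gives (3).
\end{proof}

\begin{lm}\label{l:thin}
If $V(x,y)=0$, then the layers of $I(x,y)$ are cliques. If $V$ is bounded on pairs of vertices of a convex set $Y$, then $Y$ is hyperbolic.
\end{lm}

\begin{proof}
Choose $z$ with $d(z,\cdot)$ constant on $I=I(x,y)$. Layers are convex, so a layer which is not a clique contains an induced path $(u,m,u')$. Use (S3) to choose common neighbours: $a$ of $u,m$ closer to $x$; $b$ of $u,m$ and $b'$ of $u',m$, both closer to $y$; $q$ of $u,m,a$ and $r$ of $m,b,b'$, both closer to $z$. Then $q,r\notin I$. Hence $q$ is not adjacent to $b$, so $q\ne r$, and $q,r$ are adjacent by (S3). The $4$-cycle $(q,u,b,r)$ shows that $r$ is adjacent to $u$. Symmetrically $r$ is adjacent to $u'$. By convexity $r$ lies in the layer, a contradiction.

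For the second assertion, parts (1) and (3) of Lemma~\ref{l:V} now show that the layers of any $I(x,y)$ have diameter at most $12V(x,y)+1$. Consider a quasi-median $x'y'z'$ of size $k$ in $Y$ and a geodesic $(x_0,\dots,x_k)$ from $x'$ to $y'$. Let $j=\lfloor k/2\rfloor$. Pushing $(x_0,\dots,x_j)$ and $(x_j,\dots,x_{2j})$ towards $z'$, each $j$ times, gives vertices $q,q'$ in one layer of $I(x_j,z')$. As $q\in I(x',z')$, we have $d(q,y')=k$, whereas $d(q',y')\le k-j$. So $d(q,q')\ge j$, and $k$ is bounded. Since layers and quasi-medians are bounded, geodesic triangles in $Y$ are uniformly slim.
\end{proof}

The next lemma is the source of all loxodromic elements in the proof of Theorem~\ref{thm:A}.

\begin{lm}\label{l:step}
Let $x,u,y,w$ be vertices, $f=d(w,\cdot)$, $e=e(x,u,y)$ and $E\ge e+V(x,y)+1$.
\begin{enumerate}
\item If $f(u)-f(x)>e$, then $f(y)-f(u)\ge V(u,y)-5e$.
\item If $f(u)-f(x)>4E$, then $f(y)-f(u)\ge d(u,y)-8E$.
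\end{enumerate}
\end{lm}

\begin{proof}
(1) Take $u'\in I(x,y)$ with $d(u,u')\le e$, so that $f(u')>f(x)$. For $q\in I(u',y)$ we have $u'\in I(x,q)$, so $f(q)\ge f(u')$ by (S2). Therefore $f(y)-f(u')=V_w(u',y)\ge V(u,y)-4e$.

(2) Write $V=V(x,y)$. By Lemma~\ref{l:V}(1) there are $x',y'$ with $d(x,x')+d(y',y)=V$ and $V(x',y')=0$. By the same lemma there is a geodesic from $x'$ to $y'$ along which $f$ first decreases, then is constant, and then increases at unit rate. By Lemmas \ref{l:V}(3) and \ref{l:thin}, it contains a vertex $u'$ with $d(u,u')\le e+3V+1\le3E$. Then $f(u')>f(x')$, so $f(y')-f(u')=d(u',y')$. Passing back to $u$ and $y$ costs at most $8E$.
\end{proof}

\section{Linear growth implies existence of a loxodromic element}\label{s:lin}

In Sections \ref{s:lin}--\ref{s:horo}, $G$ acts on $X$ and has a finite symmetric generating set $S\ni1$, with word length $|\cdot|$. For a vertex $o$ put
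\[
\ell=\lim_{n\to\infty}\frac1n\max_{|g|\le n}d(o,go).
\]
The following is a qualitative form of the geometric Berger--Wang identity studied in \cite{BF}.

\begin{pr}\label{p:lin}
If $\ell>0$, then $G$ contains a loxodromic element.
\end{pr}

\begin{proof}
Let $T$ be the shift on $S^{\mathbb Z}$. For $\omega\in S^{\mathbb Z}$ define $g_0=1$, $g_{m+1}=g_m\omega_m$ and $\gamma(m)=g_mo$ for $m\in\mathbb Z$. We use the semi-uniform subadditive ergodic theorem of Schreiber, Sturman and Stark \cite[Appendix A]{Mor}: for a continuous subadditive sequence $\varphi_n$ over a compact metric system, $\lim\frac1n\max\varphi_n$ is the supremum of $\lim\frac1n\int\varphi_n\,d\mu$ over ergodic measures $\mu$. So we can fix an ergodic $\mu$ for which, by Kingman's theorem, $d(o,\gamma(m))/m\to\lambda>0$ almost surely as $m\to\infty$. Applying Kingman's theorem to the metric $D$ gives $V(o,\gamma(m))/m\to\nu\in[0,\lambda]$.

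Almost surely, for integers $a\le b$ and $N=\max\{|a|,|b|\}$,
\begin{equation}\label{eq:king}
d(\gamma(a),\gamma(b))=\lambda(b-a)+o(N),\qquad V(\gamma(a),\gamma(b))=\nu(b-a)+o(N).
\end{equation}
Indeed, given $\eta>0$, consider the set of $\omega$ for which both errors are at most $\eta b+C$ when $a=0$. It has positive measure for large $C$. By Birkhoff's theorem, $T^{a'}\omega$ lies in it for some $a'\le a$ with $a-a'=o(N)$, and $\gamma$ has bounded steps.

Let $\kappa=\nu$ if $\nu>0$ and $\kappa=\lambda$ otherwise, and let $\varepsilon=\kappa/1000$. Choose $r\ge1/\varepsilon$ and a set $\Omega$ of positive measure on which the errors in \eqref{eq:king} are at most $\varepsilon N$ whenever $N\ge r$. Shrinking $\Omega$, we may assume that $(\omega_{-r},\dots,\omega_{r-1})$ is constant on it. By Poincar\'e recurrence there are $\omega\in\Omega$ and $n\ge6r$ with $T^n\omega\in\Omega$. For $g=g_n$ we then have $\gamma(n+m)=g\gamma(m)$ whenever $|m|\le r$.

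Choose $k\ge1$ with $3\cdot2^kr\le n<6\cdot2^kr$. Let $x_0,\dots,x_p$ be the values of $\gamma$ at the times
\[
0,\ r,\ 2r,\ 4r,\ \dots,\ 2^kr,\ n-2^kr,\ \dots,\ n-2r,\ n-r,\ n,
\]
and let $\tau_i$ be the time between $x_{i-1}$ and $x_i$. Extend these sequences by $x_{i+p}=gx_i$ and $\tau_{i+p}=\tau_i$. Put $\tau=\min\{\tau_i,\tau_{i+1}\}$. Up to a power of $g$, the triple $(x_{i-1},x_i,x_{i+1})$ consists of values of $\gamma$ at times which are all within $10\tau$ of $0$, or all within $10\tau$ of $n$. Since $\omega,T^n\omega\in\Omega$, its three pairs satisfy \eqref{eq:king} with errors at most $10\varepsilon\tau$. In particular, its defect is at most $30\varepsilon\tau$.

Let $f=d(x_0,\cdot)$. We claim that $f(x_i)-f(x_{i-1})\ge\kappa\tau_i/2$ for all $i\ge1$. This is clear for $i=1$; assume it for $i$. If $\nu>0$, Lemma~\ref{l:step}(1) gives $f(x_{i+1})-f(x_i)\ge\nu\tau_{i+1}-160\varepsilon\tau$. If $\nu=0$, Lemma~\ref{l:step}(2) with $E=41\varepsilon\tau$ gives $f(x_{i+1})-f(x_i)\ge\lambda\tau_{i+1}-338\varepsilon\tau$. Either bound proves the claim. Hence $d(o,g^jo)\ge\kappa nj/2$ for all $j\ge0$.
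\end{proof}

\section{Height functions}\label{s:height}

\begin{df}
A \emph{height function} is a $1$-Lipschitz map $h\colon X\to\mathbb Z$ with convex sublevel sets, such that every vertex has a neighbour of smaller height.
\end{df}

\begin{pr}\label{p:height}
If $\ell=0$ and the orbits of $G$ are unbounded, then $X$ embeds isometrically and equivariantly in a systolic graph with a $G$-invariant height function.
\end{pr}

\begin{proof}
For $\varepsilon>0$ put
\[
f_\varepsilon(x)=\max_{g\in G}\big(d(x,go)-\varepsilon|g|\big).
\]
As $\ell=0$, the terms tend to $-\infty$ when $|g|\to\infty$. The function $f=f_\varepsilon$ is nonnegative and $1$-Lipschitz, has convex sublevel sets, and satisfies $|f(gx)-f(x)|\le\varepsilon|g|$. Since orbits are unbounded, $f_\varepsilon(o)\to\infty$ as $\varepsilon\to0$.

\smallskip
\emph{Step 1. If $V(x,y)\ge f(y)-f(x)+7$, then some $x'\in B_2(x)$ has $f(x')\le f(x)-1$.}
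Consider the finitely many $z=go$ with $d(x,go)-\varepsilon|g|>f(x)-3$. For each of them
\[
2\big(d(z,x)-d(z,I(x,y))\big)=V_z(x,y)+d(z,x)-d(z,y)>4 .
\]
By Lemma~\ref{l:V}(1), some geodesic from $x$ to $y$ begins with two steps $(x,p_z,q_z)$ towards $z$. By (S3) the vertices $p_z$ have a common neighbour $x'$ closer to $y$, and $d(x',q_z)\le1$. So $d(z,x')\le d(z,x)-1$ for these $z$. All other terms of $f(x')$ are at most $f(x)-3+2$.

\smallskip
\emph{Step 2. We have $f_\varepsilon(o)-\inf f_\varepsilon\to\infty$ as $\varepsilon\to0$.}
Suppose that this difference is at most an integer $\Delta$ along a sequence $\varepsilon\to0$. Let $Y$ be the convex hull of $Go$. Any $x,y\in Y$ lie in the convex hull of finitely many orbit points, so $f(x),f(y)\le\inf f+\Delta+1$ for small $\varepsilon$ in the sequence. If $V(x,y)\ge9\Delta+16$, then Step 1 can be applied $\Delta+2$ times, because each move changes $V$ by at most $8$. This would take $f$ below its infimum. Hence $V$ is bounded on $Y$, and $Y$ is $\delta$-hyperbolic for some $\delta$ by Lemma~\ref{l:thin}.

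Put $M=f(o)$ and choose $g_0$ with $d(o,g_0o)=M+\varepsilon|g_0|$. Let $x\in I(o,g_0o)$ be at distance $t=\lfloor M/2\rfloor$ from $o$. For every $g$ we have $d(g_0o,go)\le M+\varepsilon|g_0|+\varepsilon|g|$, so \eqref{eq:hyp} gives
\[
d(x,go)\le\max\{M-t,t\}+\varepsilon|g|+\delta .
\]
Thus $f(x)\le M/2+1+\delta$. This is a contradiction when $M$ is large.

\smallskip
\emph{Step 3.} Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$. Let $X^*$ be the set of bounded sequences in $X$ with the distance $\lim_{\mathcal U}d(x_k,y_k)$, where sequences at distance $0$ are identified. This is the path metric of a graph containing $X$. An isometric cycle in $X^*$ gives one of the same length in $X$, so $X^*$ is systolic. The function
\[
F((x_k))=\lim\nolimits_{\mathcal U}\big(f_{1/k}(x_k)-f_{1/k}(o)\big)
\]
is $G$-invariant and $1$-Lipschitz, and its sublevel sets are convex. Fix $j$. For small $\varepsilon$, Step 2 gives $y$ with $f_\varepsilon(y)\le f_\varepsilon(o)-j-7$, and repeating Step 1 gives $x\in B_{2j}(o)$ with $f_\varepsilon(x)\le f_\varepsilon(o)-j$. Hence $Y_j=\{F\le-j\}$ is nonempty. It is invariant and convex, and $d(o,Y_j)\ge j$. By (S2),
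\[
h((x_j))=\lim\nolimits_{\mathcal U}\big(d(x_j,Y_j)-d(o,Y_j)\big)
\]
is an invariant height function on $(X^*)^*$.
\end{proof}

From now until the end of Section~\ref{s:horo}, $X$ carries a height function $h$. A walk or clique is \emph{horizontal} if $h$ is constant on it. We say that $y$ is \emph{below} $x$, or a \emph{descendant} of $x$, if $h(x)-h(y)=d(x,y)$; then $x$ is \emph{above} $y$. Let $P(x)$ be the set of descendants of $x$. The set of those at depth $n$,
\[
P_n(x)=B_n(x)\cap\{h\le h(x)-n\},
\]
is convex. A horizontal walk can be pushed down, that is, towards a sublevel set. By (S3), a finite horizontal clique lying strictly above a vertex $c$ has a common lower neighbour above $c$.

\begin{lm}\label{l:cone}\leavevmode
\begin{enumerate}
\item $\diam P_{n+1}(x)\le\diam P_n(x)+1$. In particular, $\diam P_n(x)\le n$.
\item Let $x,y$ be joined by a horizontal walk of length $r$. Then $P_r(x)\cap P_r(y)\ne\emptyset$, and each vertex of $P_n(y)$ is joined to $P_n(x)$ by a horizontal walk of length $r$.
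\item Every finite set of vertices has a common descendant.
\item If $u\in I(x,y)$ and $h(x)=h(u)=h(y)$, then $P(x)\cap P(y)\subseteq P(u)$.
\item $P_n(x)$ is chordal, and $V$ vanishes on pairs of its vertices.
\end{enumerate}
\end{lm}

\begin{proof}
For (1), push down a geodesic of $P_n(x)$ and extend it at both ends. For (2), push the walk down repeatedly, extending it at neither end or at one end. By (1) and (2), two descendants of a vertex have a common descendant. So having a common descendant is an equivalence relation, and it holds for adjacent vertices. This gives (3). Part (4) is the convexity of balls around a common descendant.

If $z$ is a common descendant of $y,y'\in P_n(x)$, then $d(z,\cdot)$ is constant on $I(y,y')$ by (4), so $V(y,y')=0$. Chordality of layers is due to Osajda and Przytycki \cite{OP}, and we recall the argument. Let $\Gamma\subseteq P_n(x)$ be an induced cycle of length at least $4$, with a common descendant $z$ at depth $m$. Let $U,U'$ be the full subcomplexes spanned by $\Gamma\cup B_{n-1}(x)$ and $\Gamma\cup B_{m-1}(z)$. They are simply connected, since loops can be pushed into the balls. The two balls are at distance $2$, so $U\cap U'=\Gamma$ and $U\cup U'$ is full. Being simply connected and aspherical, $U\cup U'$ is contractible. The Mayer--Vietoris sequence gives $H_1(\Gamma)=0$, a contradiction.
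\end{proof}

\begin{lm}\label{l:split}
Let $(a,b)$ be a horizontal edge and let $c\in P_k(a)\setminus P(b)$.
\begin{enumerate}
\item If $c'\in P_k(b)\setminus P(a)$, then $d(c,c')>k$.
\item If a lower neighbour of $b$ is above a lower neighbour of $c$, then it is adjacent to $a$.
\end{enumerate}
\end{lm}

\begin{proof}
We show that $c$ and a vertex $c'\in P_l(b)\setminus P(a)$ have no common descendant $z$ of height $h(a)-k-l$. The case $l=k$, together with Lemma~\ref{l:cone}(2) and convexity of $P_k(a)\cup P_k(b)$, gives (1). The case $l=1$ gives (2).

Suppose that $z$ exists. Choose ascending paths $(z_{i,0})_{i\le l}$ from $z$ to $c$ and $(z_{0,j})_{j\le k}$ from $z$ to $c'$. Let $Y=\{a,b\}$. A neighbour of a vertex of $P(a)\cup P(b)$ that is closer to $Y$ is one level higher and again lies in $P(a)\cup P(b)$. Inductively, for $i<l$ and $j<k$, the vertices $z_{i+1,j}$ and $z_{i,j+1}$ are neighbours of $z_{i,j}$ closer to $Y$. By (S3) they have a common neighbour $z_{i+1,j+1}$ still closer to $Y$. Then $z_{l,k}\in Y$ is above both $c$ and $c'$, a contradiction.
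\end{proof}

\begin{lm}\label{l:far}
Let $a,b\in P_K(v)$ and $n\ge K\ge1$. If $c\in P_n(a)\setminus P(b)$ and $c'\in P_n(b)\setminus P(a)$, then $d(c,c')>n-K$.
\end{lm}

\begin{proof}
Let $A$ and $A'$ be the sets of vertices above $c$ and above $c'$. By Lemma~\ref{l:split}(1), it suffices to find a horizontal edge from $A\setminus A'$ to $A'\setminus A$ at a height greater than $h(a)-K$. Suppose that there is none. At these heights each edge of a horizontal walk in $A\cup A'$ lies in $A$ or in $A'$, and can be pushed down within the same set.

Start with the trivial walk $(v)$ and push it down $K$ times, extending it along descending paths from $v$ to $a$ and to $b$. This gives a horizontal walk of length $K$ in $A\cup A'$ from $a$ to $b$. Now push it down $K-1$ times without extending it. The first vertex stays in $A$, because the first edge lies in $A$. It stays outside $A'$, because it is below $a$. Likewise the last vertex stays in $A'\setminus A$. We end with an edge of the excluded kind.
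\end{proof}

\section{Groups preserving a height function}\label{s:horo}

\begin{pr}\label{p:horo}
If $G$ preserves $h$, then $G$ has bounded orbits or contains a loxodromic element.
\end{pr}

By Lemma~\ref{l:cone}(1), the sequence $n-\diam P_n(x)$ is nondecreasing. Call $x$ \emph{wide} if it is bounded and \emph{narrow} otherwise. Fix a vertex $o$, wide if possible. Let $a$ be a common descendant of the vertices $so$, $s\in S$, at some depth $K\ge1$. Then
\begin{equation}\label{eq:base}
sa\in P_K(o)\quad\text{for all }s\in S .
\end{equation}
We prove the proposition separately in the two cases.

\subsection{The wide case.}
Assume that $o$ is wide and that the orbits are unbounded. Choosing $a$ lower, we may assume that $\diam P_j(o)\ge j-K$ for all $j$. For $n\ge7K$ put $L=P_{n+K}(o)$ and $A=P_n(a)$. Below, $O(1)$ denotes a quantity bounded in terms of $K$ only.

The graph $L$ is chordal, of diameter between $n$ and $n+K$. By \eqref{eq:base} and Lemma~\ref{l:cone}, each $sA$ with $s\in S$ is a $K$-dense subset of $L$. Let $m$ be a middle vertex of a longest geodesic in $L$. Applying \eqref{eq:hyp} to its endpoints, to $m$, and to a fourth vertex, we get
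\begin{equation}\label{eq:ecc}
\max_{y\in L}d(u,y)=n/2+d(u,m)+O(1)\quad\text{for }u\in L .
\end{equation}
Choose $z\in A$ within $K$ of $m$. We claim that there is $C$, independent of $n$, such that for all $s\in S$:
\begin{equation}\label{eq:core}
d(z,sz)\le C,\qquad L\cap B_{n/2-C}(z)\subseteq sA .
\end{equation}
Indeed, $sA$ lies within $n/2+O(1)$ of $sz$, and hence so does $L$. So \eqref{eq:ecc} gives the first assertion. For the second, let $c\in L\setminus sA$ and choose $b\in P_{4K}(o)$ above $c$. We have
\[
\diam(P(b)\cap L)\le n-3K<n-2K\le\diam sA,
\]
so there is $c'\in sA\setminus P(b)$. Choose $b'\in P_{3K}(sa)$ above $c'$; it is not above $c$. Lemma~\ref{l:far} for $b,b'\in P_{4K}(o)$ gives $d(c,c')>n-7K$. By \eqref{eq:ecc}, $d(c,z)\ge n/2-O(1)$, as claimed.

The rest follows the proof that finitely generated groups have no parabolic actions on quasi-trees \cite{Man}. Put $E=2C+3+\delta_0$, take an integer $R>12E+C+1$, and fix $n$ with $n/2-C\ge4R+2C$. Take a path $1=g_0,\dots,g_r$ in the Cayley graph, stopped at the first time when $d(z,g_rz)\ge2R$. The vertices $g_iz$ are pairwise within $4R+2C$. By \eqref{eq:core}, $g_iz\in g_jA$ implies $g_iz\in g_{j\pm1}A$. Hence $g_iz\in g_jA$ for all $i,j$.

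Apply Lemma~\ref{l:chordal} in $A$ to the broken geodesic through the vertices $g_iz$. Some $g_jz$ is within $C+1$ of a middle vertex of a geodesic from $z$ to $g_rz$. Put $t_1=g_j^{-1}$ and $t_2=g_j^{-1}g_r$. Then
\[
t_i^{\pm1}z\in A,\qquad d(z,t_iz)>12E,\qquad e(t_1z,z,t_2z)\le2C+2 .
\]
As $A$ is $\delta_0$-hyperbolic, for each $i\in\{1,2\}$ there is $\sigma(i)\in\{1,2\}$ with $e(t_i^{-1}z,z,t_{\sigma(i)}z)\le E-1$. Moreover $V(t_i^{-1}z,t_{\sigma(i)}z)=0$ by Lemma~\ref{l:cone}(5). Choose $i$ with $\sigma^2(i)=i$, and write $t=t_i$, $t'=t_{\sigma(i)}$. Apply Lemma~\ref{l:step}(2) successively along the sequence $z,tz,tt'z,tt'tz,\dots$. The distance from $z$ grows by more than $4E$ at each step, so $tt'$ is loxodromic.

\subsection{The narrow case.}
Assume that all vertices are narrow. We show that the orbits are bounded.

Write $x\preceq y$ if all sufficiently low descendants of $x$ are below $y$. This is a $G$-invariant preorder. Write $x\prec y$ if moreover $y\not\preceq x$, and call $x,y$ \emph{equivalent} if $x\preceq y\preceq x$. If $x\not\preceq y$, then $P_n(x)\not\subseteq P(y)$ for every $n$.

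\begin{lm}\label{l:order}\leavevmode
\begin{enumerate}
\item For each $y$ and $k$, and all large $n$, the sets $P_n(v)$ with $v\in P_k(y)$ form a chain under inclusion.
\item If $\diam P_n(v)<n$ and $(v,v')$ is a horizontal edge, then $P_n(v)$ and $P_n(v')$ are nested.
\item If $x,x'\preceq y$, then $x$ and $x'$ are comparable.
\item Let $P_k(x)\subseteq P_k(y)$, and let $n$ be as in (1). If $u\in P_k(y)$ and $P_n(u)\not\subseteq P(x)$, then $P_{k+n}(x)\subseteq P(u)$. In particular, if $x\prec y$, then $x\preceq u$ for some $u\in P_k(y)$.
\end{enumerate}
\end{lm}

\begin{proof}
If two of the sets in (1) are not nested, then $\diam P_{n+k}(y)>n-k$ by Lemma~\ref{l:far}, which fails for large $n$. If the sets in (2) are not nested, then Lemmas \ref{l:split}(1) and \ref{l:cone}(2) give $\diam P_n(v)\ge n$.

For (3), choose $k$ so that $x$ and $x'$ have descendants of height $h(y)-k$ and all of these are below $y$. At height $h(y)-k-n$, the descendants of $x$ and those of $x'$ are then two unions of members of the chain in (1). Such unions are nested. In (4), $P_n(u)$ is contained in no $P_n(v)$ with $v\in P_k(x)$, so it contains all of them.
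\end{proof}

By \eqref{eq:base}, $a$ and $sa$ are comparable for every $s\in S$. Choose $k$ so that $P_k(a)$ and $P_k(sa)$ are nested for all $s\in S$, and equal when $a$ and $sa$ are equivalent. If they are always equal, then $P_k(a)$ is a bounded invariant set and we are done. Otherwise the monoid
\[
M=\{g\in G: P_k(ga)\subseteq P_k(a)\}
\]
contains an element $t$ with $ta\prec a$. It also contains $s$ or $s^{-1}$ for each $s\in S$.

Choose $k<k_1<k_2$ so that Lemma~\ref{l:order}(1) holds for $(a,k)$ with $n=k_1-k$, and for $(a,k_1)$ with $n=k_2-k_1$. Put
\[
Q=\{v\in P_{k_2}(a): ga\preceq v\text{ for some }g\in M\}.
\]
Then $gQ\subseteq Q$ for $g\in M$, and any two vertices of $Q$ are comparable. For $g\in M$, Lemma~\ref{l:order}(4) gives $v\in P_{k_2}(gta)$ with $gt^2a\preceq v\prec ga$. So $Q$ is nonempty and has no minimal element.

\begin{lm}\label{l:clique}
The set $Q$ is a clique.
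\end{lm}

\begin{proof}
Let $v,v'\in Q$. By Lemma~\ref{l:order}(3) there is $g\in M$ with $ga\preceq v,v'$. Replacing $g$ by $gt$, we may assume that $ga\prec a$.

By Lemma~\ref{l:order}(4) there is $u_0\in P_k(a)$ with $ga\preceq u_0$. Take a walk $(u_0,\dots,u_k)$ in $P_k(a)$ ending in $P_k(g^{2k+2}a)$. Then $g^{2k+1}a\not\preceq u_k$. Let $i\ge1$ be the least index with $g^{2i+1}a\not\preceq u_i$, and put $u=g^{-2i}u_{i-1}$ and $w=g^{-2i}u_i$. Using Lemma~\ref{l:order}(3), we see that $(u,w)$ is a horizontal edge with
\[
w\preceq ga\prec a\prec g^{-1}a\preceq u .
\]
As $u\in P_k(g^{-2i}a)\supseteq P_k(a)$, Lemma~\ref{l:order}(4) gives $P_{k_1}(a)\subseteq P(u)$. By the choice of $k_2$, some $b\in P_{k_1}(a)$ is above both $v$ and $v'$.

Take $c\in P(u)\setminus P(a)$ very low. By Lemma~\ref{l:cone}(2) it has a lower neighbour $q\in P(w)$. Since $w\preceq v,v'$, the vertex $q$ is below $v$ and $v'$. On a descending path from $u$ to $b$, let $x_0$ be the first vertex not above $c$. Its predecessor has a lower neighbour $y_0$ above $c$, and $(x_0,y_0)$ is a horizontal edge. Fix a descending path $(y_0,y_1,\dots)$ to $c$.

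Let $(x_0,\dots,x_r)$ be a descending path to $v$. Each $x_j$ is above $q$ and not above $c$. If $x_j$ is adjacent to $y_j$, then $x_{j+1}$ is adjacent to $y_j$ by Lemma~\ref{l:split}(2), and hence to $y_{j+1}$. So $v$ is a lower neighbour of $y_{r-1}$. The same holds for $v'$, and (S3) completes the proof.
\end{proof}

Call an edge \emph{good} if it lies in a horizontal triangle whose third vertex is strictly smaller, for $\prec$, than both its ends.

\begin{lm}\label{l:good}
If $(u,v)$ and $(u',v)$ are distinct good edges and $v\prec u,u'$, then $(u,u')$ is a good edge.
\end{lm}

\begin{proof}
It suffices to show that $u$ and $u'$ are adjacent, since $v$ then serves as the third vertex. Suppose they are not. By Lemma~\ref{l:cone}(4), $P(u)\cap P(u')\subseteq P(v)$. Let $w,w'$ be the third vertices for the two edges. By Lemma~\ref{l:order}(3) and symmetry, assume that $w\preceq w'$. At one very low height choose
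\[
c\in P(u)\setminus P(v),\qquad c'\in P(u')\setminus P(v),\qquad c''\in P(v)\setminus P(w').
\]
The vertex $c$ has a lower neighbour $q\in P(w)$, and $q$ is below $w'$, $v$ and $u'$. Let $v_1$ be a common lower neighbour of $w',v,u'$ above $q$. By Lemma~\ref{l:split}(2), $v_1$ is adjacent to $u$ as well. It is not above $c''$.

By Lemma~\ref{l:order}(1), $u$ has a lower neighbour $u_1$ above $c$ and $c''$, and $u'$ has a lower neighbour $u_1'$ above $c'$ and $c''$. Both are adjacent to $v_1$. By Lemma~\ref{l:cone}(4), $v_1\notin I(u_1,u_1')$, so $d(u_1,u_1')\le1$. Since $c$ is below neither $v$ nor $u'$, the vertex $u_1$ is adjacent to neither of them. Likewise $u_1'$ is adjacent to neither $v$ nor $u$. Thus $(v,u,u_1,u_1',u')$ is an induced $5$-cycle, a contradiction.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{p:horo}]
Choose $n$ with $\diam P_{n+k_2}(a)<n$. Given $g\in G$, take a path $1=g_0,\dots,g_r=g$ in the Cayley graph. Each $g_iQ$ meets infinitely many equivalence classes, so we can choose pairwise inequivalent vertices $v_i\in g_iQ$. The cliques $g_iQ$ and $g_{i+1}Q$ are nested and have no minimal elements. Hence every $(v_i,v_{i+1})$ is a good edge.

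Take a shortest subsequence from $v_0$ to $v_r$ in which consecutive vertices form good edges. Since $\diam P_n(v_i)<n$, Lemma~\ref{l:order}(2) shows that the sets $P_n(\cdot)$ of consecutive vertices are nested. These vertices are inequivalent, so they are strictly comparable and the inclusion agrees with $\prec$. By Lemma~\ref{l:good}, the subsequence has no interior local minimum. It therefore increases up to some $v_j$ and then decreases. Thus $P_n(v_0)\cup P_n(v_r)\subseteq P_n(v_j)$, and $d(a,ga)\le2k_2+3n$. This bound does not depend on $g$.
\end{proof}

\section{Small cancellation}\label{s:sc}

We follow the conventions of \cite{DG}. A \emph{graphical complex} $X$ is obtained from a connected graph $\Theta$, its \emph{$1$-skeleton}, by attaching cones over a family of finite connected simplicial graphs without leaves, immersed in $\Theta$. These graphs are the \emph{relators}. No two of them are isomorphic over $\Theta$, and automorphisms of $X$ preserve $\Theta$. A classical complex is of this form once $2$-cells with the same boundary are identified.

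From now on $X$ is simply connected and satisfies $C(6)$ or \cftf. Then relators embed in $\Theta$, and a nonempty intersection of two distinct relators is a tree \cite{OPry,CCGHO}. Reduced paths in such intersections are pieces. By $C(p)$, a closed path in a relator made of fewer than $p$ pieces is null-homotopic in that relator.

We may assume that $\Theta$ has an edge. Along each edge lying in no relator, attach a triangular relator with two new edges. This gives a complex $X^+\supseteq X$ satisfying the same conditions. Let $W$ be the \emph{Wise graph}: its vertices are the relators of $X^+$, and two are adjacent if they meet. An automorphism which is loxodromic on $W$ is loxodromic on $\Theta$. We need two facts.

\begin{itemize}
\item In the $C(6)$ case, $W$ is systolic, and finitely many pairwise intersecting relators share a vertex \cite{Wis,OPry}.
\item In the \cftf\ case, the incidence graph of vertices and relators is the $1$-skeleton of a quadric complex. In particular, any three of its vertices have a median and each of its $6$-cycles has a diagonal. Hoda \cite{Hod} proves this for classical complexes. His proof uses only the properties of intersections stated above and the strong Helly property, which holds for graphical complexes by \cite[Section 6]{CCGHO}.
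\end{itemize}

Fix a relator $O$ and write $|R|=d_W(O,R)$. For $|R|\ge1$, let $L(R)$ be the set of vertices of $R$ that lie in a relator at distance $|R|-1$ from $O$.

\begin{lm}\label{l:cells}
Let $|R|=n\ge1$ and let $R'$ meet $R$.
\begin{enumerate}
\item $|R'|\le n$ if and only if $R'$ meets $L(R)$.
\item If $|R'|=n+1$, then $L(R')$ is the set of vertices of $R'$ that lie in a relator meeting $L(R)$.
\item If each edge $e$ of an embedded cycle in $R$ lies in a relator $R_e\ne R$, then $|R_e|=n+1$ for some $e$.
\end{enumerate}
\end{lm}

\begin{proof}
A relator meeting $L(R)$ is at distance at most $n$ from $O$. This gives one direction of (1) and one inclusion in (2). The other direction of (1) is clear if $|R'|=n-1$ or $R'=R$, so it remains to treat $|R'|=n$.

In the $C(6)$ case, (S3) gives a relator at distance $n-1$ meeting $R$ and $R'$. The three share a vertex, which proves (1). In (2), any relator at distance $n$ meeting $R'$ meets $R$ by (S3), and so meets $L(R)$.

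In the \cftf\ case, work in the incidence graph, and consider a vertex at distance at least $2$ from $O$. Any finite set of its neighbours closer to $O$ has a common neighbour still closer to $O$. For two neighbours this is a median, and a minimal larger counterexample would give a $6$-cycle without a diagonal. For (1), take a vertex of $R\cap R'$; if it is not in $L(R)$, apply this property to its neighbours $R$ and $R'$. For (2), apply it to a vertex of $L(R')$ and a vertex of $R\cap R'$, and use (1). The property also shows that $L(R)$ lies in a single relator at distance $n-1$.

For (3), suppose that all $|R_e|\le n$. By (1), there are vertices $p_e\in R\cap R_e\cap R_e^-$ with $|R_e^-|=n-1$. In the \cftf\ case take all $R_e^-$ equal. In the $C(6)$ case they pairwise intersect by (S3). In both cases some vertex $p\in R$ lies in every $R_e^-$. Join $p$ to $p_e$ in $R\cap R_e^-$, and join $p_e$ to both ends of $e$ in the tree $R\cap R_e$. Up to homotopy in $R$, the cycle decomposes into loops passing through $p$, $p_e$, the common vertex of $e$ and $e'$, and $p_{e'}$, where $e,e'$ are consecutive edges. Each loop consists of at most four pieces, and cyclically of at most three in the \cftf\ case. So the cycle is null-homotopic in the graph $R$, a contradiction.
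\end{proof}

Let $X'$ be the barycentric subdivision of $X$, where each cone is first divided into triangles over the edges of its relator. Given a subcomplex $Z\subseteq X'$, call a relator \emph{active} if its cone contains a triangle of $Z$.

\begin{lm}\label{l:collapse}
Let a group $G$ act on $X$ and preserve a subcomplex $Z\subseteq X'$. Assume that either
\begin{enumerate}[(a)]
\item the active relators form a bounded set in $W$, or
\item $Z$ has finitely many orbits of simplices, and no element of $G$ is loxodromic on $W$.
\end{enumerate}
Then $Z$ admits an equivariant deformation retraction onto a subgraph.
\end{lm}

\begin{proof}
We collapse $Z$ in rounds. At the start of a round, call an edge \emph{shared} if it lies in triangles of $Z$ from two different cones. In each cone, collapse triangles through free edges that are not shared, for as long as possible. This takes finitely many steps in each cone, and different cones do not interfere. It can be done equivariantly, because the three edges of a triangle of $X'$ lie in different orbits.

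After the round, the triangles left in a cone form the cone over a subgraph without leaves, all of whose edges were shared. So a relator $R$ that is still active contains a cycle whose edges lie in other relators that were active before the round. If $|R|\ge1$, then one of these is at distance $|R|+1$ from $O$, by Lemma~\ref{l:cells}(3).

In case (a), the largest value of $|R|$ over active relators therefore drops in each round, until at most $O$ is active. One more round leaves a graph.

In case (b), the process stabilises after finitely many rounds. Suppose that active relators remain, and take $O$ to be one of them. Then $W$ contains a path $(R_n)_{n\ge1}$ of active relators with $|R_n|=n$. Relators are finite, so the pairs $(R_n,L(R_n))$ fall into finitely many orbits. Hence $gR_i=R_{i+p}$ and $gL(R_i)=L(R_{i+p})$ for some $g\in G$ and $p\ge1$. Define $T_n=R_n$ for $i\le n\le i+p$, and $T_{n+p}=gT_n$. We claim that for $n\ge i$,
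\[
|T_n|=n,\qquad |T_{n+p}|=n+p,\qquad L(T_{n+p})=gL(T_n).
\]
Suppose this holds up to $n$. Then $|T_{n+1}|=n+1$, so $T_{n+1}$ misses $L(T_n)$. Therefore $T_{n+p+1}$ misses $L(T_{n+p})$, and parts (1) and (2) of Lemma~\ref{l:cells} give the claim for $n+1$. So $g$ is loxodromic on $W$, a contradiction.
\end{proof}

\section{Proofs of Theorems \ref{thm:A} and \ref{thm:B} and of Corollary \ref{cor:C}}\label{s:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Assume that the orbits are unbounded. If $\ell>0$, apply Proposition~\ref{p:lin}. If $\ell=0$, apply Proposition~\ref{p:horo} to the graph given by Proposition~\ref{p:height}. The embedding is isometric and equivariant, so the resulting element is loxodromic on the original complex.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
No element of $G$ is loxodromic on $W$.

(1) Fix a vertex $o\in X'$. For each $g$ among the $s_i$ and $s_is_j$, choose an edge path $\alpha_g$ in $X'$ from $o$ to a vertex fixed by $g$. Then $\beta_g=\alpha_g\cdot(g\alpha_g)^{-1}$ runs from $o$ to $go$. Choose a finite connected subcomplex $F$ containing these paths, in which all the loops $\beta_{s_i}\cdot(s_i\beta_{s_j})\cdot\beta_{s_is_j}^{-1}$ are null-homotopic. The complex $Z=GF$ is connected.

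Let $\widetilde Z$ be its universal cover, with base vertex $\tilde o$. Let $\tilde g$ be the lift of $g$ taking $\tilde o$ to the end of the lift of $\beta_g$. It fixes the end of the lift of $\alpha_g$. By the choice of $F$, we have $\tilde s_i\tilde s_j=\widetilde{s_is_j}$. The deformation retraction of Lemma~\ref{l:collapse}(b) lifts to an equivariant retraction of $\widetilde Z$ onto a tree. All $\tilde s_i$ and $\tilde s_i\tilde s_j$ fix points of this tree. By Serre's lemma \cite[I.6.5]{Ser}, the $\tilde s_i$ then have a common fixed point. Its image in $Z$ is fixed by $G$.

(2) By Theorem~\ref{thm:A}, $G$ has a bounded orbit in $W$. Its convex hull $Y$ is bounded and invariant. Consider the cones of $X^+$ over the relators in $Y$. They are contractible, their pairwise intersections are connected or empty, and their nerve is the systolic complex spanned by $Y$. So their union is simply connected. It deformation retracts onto its intersection $Z$ with $X$. By Lemma~\ref{l:collapse}(a), $Z$ retracts onto an invariant tree.

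For the last assertion, an element fixing a point of $X$ has a finite orbit of vertices in $\Theta$. So it is not loxodromic, and (1) applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
Let $N$ bound the orders of the stabilisers of vertices of $\Theta$. Stabilisers of cone points are finite, and stabilisers of all other points have order at most $2N$. By Theorem~\ref{thm:B}, every finitely generated subgroup fixes a point, and is therefore finite.

The fixed set of a finite subgroup $H$ is connected. Indeed, join two fixed vertices $p,q\in X'$ by a path $\gamma$. Take a finite connected $H$-invariant subcomplex $Z$ in which all loops $\gamma\cdot(g\gamma)^{-1}$, $g\in H$, are null-homotopic. Then $H$ lifts to $\widetilde Z$, fixing both ends of a lift of $\gamma$. The lifted deformation retraction of Lemma~\ref{l:collapse}(a) moves these ends through fixed points into a tree, where fixed sets are connected.

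If $G$ were infinite, it would contain a finite subgroup $H$ with $|H|>2N$. The fixed set of $H$ is connected and consists of cone points, so it is a single point $p$. For any $g\in G$ the group $\langle H,g\rangle$ has a fixed point, which must be $p$. So $G$ fixes $p$ and is finite, a contradiction.
\end{proof}

\end{document}
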